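\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ex}{\operatorname{ex}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\hat}{\widehat}
\numberwithin{equation}{section}

\begin{document}

\title{Momentary $m$-dependence and random partitions in the random-cluster dynamics with an application to cutoff up to the critical point}
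\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heat-bath dynamics of the random-cluster model on the torus $(\IZ/n\IZ)^d$. This is a dynamic network in which the rate at which an edge appears depends on whether its endpoints are already connected. The range of dependence is therefore random, unbounded and time-varying. Cutoff for this chain was known for sufficiently small edge parameter $p$, with a window of order $\log\log n$. We prove cutoff with a bounded window for all $d\geq2$, all real $q>1$ and all $p<p_c$. It occurs at time $(d/(2\lambda)+o(1))\log n$, where $\lambda$ is the limit of the spectral gaps. The same holds for $p>p_c$ under weak spatial mixing, and hence for every $p\neq p_c$ if $d=2$ or $q=2$. The proof shows that after a bounded time the network is approximately momentarily-$m$-dependent. Random partitions then allow us to replace it by a family of independent slabs. No logarithmic Sobolev inequality is needed.
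\end{abstract}

\section{Introduction}

Networks whose edges appear and disappear according to their current connectivity are a basic tool for simulating the Ising and Potts models (see e.g. Grimmett \cite{Gr06}). The standard example is the following. Let $E$ be the edge set of the torus $(\IZ/n\IZ)^d$ and $N:=|E|=dn^d$. A configuration $\omega\in\{0,1\}^E$ declares every edge open or closed. For $p\in(0,1)$ and $q>1$ the random-cluster measure is
$$\pi(\omega)\propto p^{|\omega|}(1-p)^{N-|\omega|}q^{k(\omega)},$$
where $|\omega|$ counts the open edges and $k(\omega)$ the connected components. In the \emph{random-cluster dynamics}, also called FK dynamics, every edge is updated at rate one. It becomes open with probability $p$ if its endpoints are joined by other open edges, and with probability $\hat p:=p/(p+q(1-p))<p$ otherwise. Let $\tmix(\epsilon)$ be the first time at which the total variation distance to $\pi$ is at most $\epsilon$ for every initial state. The dynamics has \emph{cutoff} if $\tmix(\epsilon)/\tmix(1-\epsilon)\to1$ as $n\to\infty$ for every $\epsilon$. The difference $\tmix(\epsilon)-\tmix(1-\epsilon)$ is called the \emph{window}.

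Ganguly and Seo \cite{GS20} proved cutoff for sufficiently small $p$, with a window of order $\log\log n$. To our knowledge it has remained open whether cutoff persists up to the critical point $p_c=p_c(q,d)$, and whether it occurs above $p_c$. The particular difficulty of this model is that one update may inspect the whole torus. We are guided by two observations:
\begin{enumerate}
\item The distance up to which an update has to inspect the network is determined by the network itself. After a bounded time this distance has exponential tails, whatever the initial state.
\item Given a state reached at such a time, distant regions evolve almost independently for much longer than it takes to mix.
\end{enumerate}

The second observation is a version of \emph{momentary-$m$-dependence}, a concept introduced by Krei{\ss} \cite{Kr19} for counting processes on dynamic networks. In that work it is a modelling assumption, used alongside random partitions of the network into distant blocks which are then replaced by independent copies. Our contribution is to prove an approximate form of this property for the random-cluster dynamics and to deduce cutoff from it. Theorem \ref{thm:main} covers the whole subcritical phase in every dimension, and the supercritical phase wherever weak spatial mixing holds. It identifies the mixing time to first order and shows that the window is bounded. The last statement improves on \cite{GS20} even for small $p$.

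For background on cutoff we refer to Levin and Peres \cite{LP17}. Mixing of the random-cluster dynamics in time $O(\log n)$ was proved by Blanca and Sinclair \cite{BS17} on planar boxes and by Gheissari and Sinclair \cite{GhS22} on tori under weak spatial mixing; see also Harel and Spinka \cite{HS22}. For the Ising model on the lattice, Lubetzky and Sly proved cutoff in \cite{LS13,LS14} and a bounded window in \cite{LS16}. At sufficiently high temperature, cutoff is known for the Swendsen--Wang dynamics (Nam and Sly \cite{NS19}) and for the Potts Glauber dynamics (\cite{LS14}, and Yang and Sly \cite{YS26} with a bounded window). Pedrotti and Salez \cite{PS25} give a criterion for non-negatively curved chains.

Several of our tools come from this literature. The recursion behind Lemma \ref{lem:settled} is due to Martinelli and Olivieri \cite{MO94} and was adapted to the random-cluster model in \cite{HS22,GhS22}. Bounding the speed of disagreements after a burn-in period is an idea of \cite{BS17}, used in the supercritical phase by Blanca and Gheissari \cite{BG23}. Our random partition is built from the update support of \cite{LS13,LS14}, where the comparison with product chains also originates. The new steps are a stopping argument which replaces the logarithmic Sobolev inequality (Proposition \ref{prop:density}) and a factorisation over slabs which keeps the window bounded (Proposition \ref{prop:product}).

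Section \ref{sec:dependence} fixes the notation and develops the dependence properties of the dynamics. In Section \ref{sec:application} we apply them to the cutoff problem. The longer proofs and the results which we quote from the literature are collected in the Appendix (Section \ref{sec:appendix}).

\section{Describing Dependence in the Random-Cluster Dynamics}
\label{sec:dependence}

We begin with the model and the assumptions in Section \ref{subsec:notation}. Section \ref{subsec:settled} describes how an edge forgets the initial state and Section \ref{subsec:mdep} how far information travels. Sections \ref{subsec:partitions} and \ref{subsec:densities} turn this into estimates for the law of the network.

\subsection{Preliminaries and Notation}
\label{subsec:notation}

The parameters $d\geq2$, $q>1$ and $p\in(0,1)$ are fixed and $n$ is large. The letters $c,C$ denote positive constants which depend only on $d,p,q$ and may change from line to line. A quantity is \emph{negligible} if it is $o(n^{-k})$ for every $k$. Such bounds, and all terms $o(1)$, are uniform in the states, times and edge sets involved. We write $\mu\approx\mu'$ if the total variation distance $\TV(\mu,\mu')$ is negligible, and $\mu|_B$ for the marginal of $\mu$ on $B\subseteq E$. Three scales are used throughout:
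\begin{equation}
\label{eq:scales}
J:=\lceil(\log n)^{1/2}\rceil,\qquad T:=\lceil(\log n)^2\rceil,\qquad m:=T^{d+3}.
\end{equation}

The distance between two edges is the sup-distance between their midpoints. Let $B_r(e)$ be the set of edges within distance $r$ of $e$, and $|B_r|\leq Cr^d$ its size. For $r\leq n/3$ we identify this box with the corresponding box in $\IZ^d$. For an edge set $B$, let $\partial B$ consist of the vertices incident both to an edge in $B$ and to an edge outside $B$. For $e\in B$ consider the increasing events
\begin{align*}
\cK(e)&:=\{\text{the endpoints of $e$ are joined by an open path in }E\setminus\{e\}\},\\
\cK_B^0(e)&:=\{\text{the endpoints of $e$ are joined by an open path in }B\setminus\{e\}\},\\
\cK_B^1(e)&:=\cK_B^0(e)\cup\{\text{both endpoints are joined to $\partial B$ by open paths in }B\setminus\{e\}\}.
\end{align*}
For $B\subseteq B'$ we have
\begin{equation}
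\label{eq:inclusions}
\cK_B^0(e)\subseteq\cK_{B'}^0(e)\subseteq\cK(e)\subseteq\cK_{B'}^1(e)\subseteq\cK_B^1(e).
\end{equation}

The \emph{noise} is a Poisson process of unit intensity on $E\times\IR\times[0,1]$. At a point $(e,t,U)$ of the noise, the edge $e$ is set open if $U\leq\hat p$, or if $U\leq p$ and $\cK(e)$ holds. Otherwise it is set closed. Let $X_t^x$ be the resulting process started from $x$ at time zero, $\nu_t^x$ its law and $P_t$ the semigroup. Let $(Z_t)_{t\in\IR}$ be the stationary process driven by the same noise. It is obtained by coupling from the past, so $Z_t$ is a function of the noise up to time $t$. The dynamics is reversible, hence $(g\pi)P_t=(P_tg)\pi$ for every density $g$. Its spectral gap is denoted by $\lambda_n$, and $\|\cdot\|_2$ is the norm of $L^2(\pi)$.

Replacing $\cK(e)$ by $\cK_B^0(e)$ or $\cK_B^1(e)$ gives the \emph{free} and the \emph{wired} dynamics in $B$. Their stationary laws are the free and wired random-cluster measures $\phi_B^0$ and $\phi_B^1$. By \eqref{eq:inclusions}, all these dynamics preserve the coordinate-wise order when driven by the same noise. Moreover, the free dynamics in $B$ stays below, and the wired dynamics stays above, any of the dynamics in a larger set if it does so initially. We make two assumptions.

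\medskip
\noindent\textbf{(A1) Off-Critical Parameter}\\
\emph{It holds that $p\neq p_c(q,d)$.}

\medskip
\noindent\textbf{(A2) Weak Spatial Mixing}\\
\emph{There are $c_1,C_1>0$ such that in $\IZ^d$, for all $r\geq1$,}
$$\Delta(r):=\phi^1_{B_r(e)}(e\text{ is open})-\phi^0_{B_r(e)}(e\text{ is open})\leq C_1e^{-c_1r}.$$

Assumption (A2) is the condition under which mixing in time $O(\log n)$ on the torus is known \cite{GhS22}. It holds for every $p<p_c$ and is expected for every $p>p_c$; see Corollary \ref{cor:main}. Both assumptions are in force from now on.

\subsection{Settled Edges}
\label{subsec:settled}

Most edges can be reconstructed from the recent noise in their vicinity.

\begin{definition}
\label{def:settled}
Let $1\leq r\leq n/3$ be an integer. Let $W_r^1(e,t)$ be the state of $e$ at time $t$ under the wired dynamics in $B_r(e)$, started at time $t-r$ with all edges open. Define $W_r^0(e,t)$ likewise, with the free dynamics and all edges closed. The edge $e$ is \emph{$r$-settled} at time $t$ if the two values agree. We denote by $\psi(r)$ the probability that they do not.
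\end{definition}

The function $\psi$ is non-increasing and does not depend on $n$. Every trajectory on the torus which starts no later than $t-r$ lies between $W_r^0(e,t)$ and $W_r^1(e,t)$. In particular,
\begin{equation}
\label{eq:finitary}
\IP\big(Z_t\neq W_r^0(\cdot,t)\big)\leq N\psi(r),
\end{equation}
and $W_r^0(e,t)$ is a function of the noise on $B_r(e)$. Let $X^1$ and $X^0$ start with all edges open and all edges closed, respectively, and put $\rho_n(t):=\IP(X_t^1(e)\neq X_t^0(e))$. By symmetry this does not depend on $e$, and $\rho_n(t)\leq\psi(r)$ for $r\leq t$.

\begin{lemma}
\label{lem:settled}
It holds that $\psi(r)\leq Ce^{-cr}$ and $c\leq\lambda_n\leq1$. Moreover,
\begin{equation}
\label{eq:rholower}
\rho_n(t)\geq c(1+t)^{-d}e^{-\lambda_nt}\qquad\text{for }0\leq t\leq T.
\end{equation}
\end{lemma}

This lemma, and all results of this section for which no proof is given here, are proved in Appendix \ref{subsec:proofs2}.

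\subsection{Momentary $m$-Dependence}
\label{subsec:mdep}

At the mixing time, roughly $\sqrt N$ edges still depend on the initial state. Lemma \ref{lem:settled} says nothing about these edges, so we need a separate bound on the range of dependence.

\begin{definition}
\label{def:ambiguous}
The edge $e$ is \emph{$R$-ambiguous} in $\omega$ if $\omega\in\cK^1_{B_R(e)}(e)\setminus\cK^0_{B_R(e)}(e)$.
\end{definition}

If $e$ is not $R$-ambiguous, its update can be carried out by looking at $B_R(e)$ alone. The smallest such $R$ is the random and time-varying range mentioned in the introduction. Initially it may be of order $n$.

\begin{lemma}
\label{lem:range}
There are constants $t_0,c_2>0$, not depending on $n$, such that for all states $x$, all $t\geq t_0$ and all $1\leq R\leq n/3$,
$$\IP(e\text{ is $R$-ambiguous in }X_t^x)\leq Ce^{-c_2R}.$$
By averaging over $x$, the same bound holds under $\pi$.
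\end{lemma}

We now approximate the dynamics by leaving out everything which is far away.

\begin{definition}
\label{def:local}
The \emph{truncated rule} at scale $R$ updates an edge $e'$ by using $\cK^0_{B_R(e')}(e')$ in place of $\cK(e')$. Let $\hat X_t^x(e)$ be the state of $e$ at time $t$ if we start from $x$, apply the truncated rule at the noise points on $B_{R^{d+3}}(e)$ and ignore all other noise points. We call $\hat X$ the \emph{localised dynamics} at scale $R$. For an initial law $\mu$ put
$$a_R(\mu):=\sum_{e\in E}\int_0^T\mu P_t(e\text{ is $R$-ambiguous})\,dt.$$
\end{definition}

Unless another scale is named we take $R=T$. Then $\hat X_t^x(e)$ depends only on the noise on $B_m(e)$ and on the restriction of $x$ to $B_{2m}(e)$. Given the present state, regions at distance more than $2m$ are thus independent under $\hat X$. This is the form of momentary-$m$-dependence which we use, and the next result transfers it to the true dynamics.

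\begin{proposition}
\label{prop:mdep}
Let $T\leq R\leq n/3$ be an integer and let $X$ start from the law $\mu$. Outside an event of probability at most $a_R(\mu)+Ne^{-R}$ the following holds for all $0\leq s\leq t\leq T$: The state $X_t$ equals the outcome of the localised dynamics at scale $R$, started from $X_s$ at time $s$.
\end{proposition}

We call a state $y$ \emph{regular} if $a_T(\delta_y)\leq e^{-c_2T/2}$.

\begin{corollary}
\label{cor:grouping}
For every $x$, the probability that $X^x_{t_0}$ is not regular is negligible. Let $\mu=\pi$, or $\mu=\nu_t^y$ with $y$ regular and $t\leq T$. If $A_1,\dots,A_k$ are non-empty edge sets at mutual distances larger than $2m$, then
$$\mu|_{A_1\cup\dots\cup A_k}\approx\mu|_{A_1}\otimes\dots\otimes\mu|_{A_k}.$$
Moreover, the number of open edges has variance at most $N^{1+o(1)}$ under $\mu$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:range}, $a_T(\nu^x_{t_0})\leq CNTe^{-c_2T}$, so the first claim follows from Markov's inequality. By \eqref{eq:finitary} and Proposition \ref{prop:mdep}, $\mu$ is at negligible distance from the law of a field whose value at $e$ is a function of the noise on $B_m(e)$. For such a field the factorisation is exact and the variance is at most $N|B_{2m}|$. The errors remain negligible because $k\leq N$.
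\end{proof}

\subsection{Random Partitions}
\label{subsec:partitions}

Corollary \ref{cor:grouping} only concerns well separated sets. The noise itself provides a random partition of this type, outside of which the initial state is forgotten.

\begin{definition}
\label{def:sparse}
An edge set is \emph{sparse} if it is a union of non-empty \emph{blocks} of diameter at most $m^2$ whose mutual distances exceed $2m$. A law $\mu$ is \emph{tame} if, for $x$ drawn from $\mu$, the event $X_J^x\neq\hat X_J^x$ has negligible probability.
\end{definition}

By Proposition \ref{prop:mdep}, every law with negligible $a_T(\mu)$ is tame, in particular $\pi$. So is $\nu_t^y$ for regular $y$ and $t\leq T-J$. For $a\in\{1,2\}$ let
$$\ex_a(\mu,\mu'):=\max_S\big(\mu(S)-a\mu'(S)\big),$$
where $S$ runs over all events. Thus $\ex_1=\TV$, and $\ex_2$ is the mass by which $\mu$ exceeds $2\mu'$.

\begin{lemma}
\label{lem:partition}
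Let $\mu,\mu'$ be tame, $\Lambda\subseteq E$ and $a\in\{1,2\}$. Up to a negligible error,
$$\ex_a\big((\mu P_J)|_\Lambda,(\mu'P_J)|_\Lambda\big)\leq\max_A\,\ex_a(\mu|_A,\mu'|_A),$$
where $A$ runs over the sparse sets all of whose blocks meet $\Lambda$.
\end{lemma}

\subsection{Local Densities}
\label{subsec:densities}

It remains to understand a single block. A bound in total variation would miss the mixing time by a factor of two, so we need a density in $L^2$. We obtain it by stopping the dynamics at the first of several trial times at which it differs from the stationary process in few edges.

\begin{proposition}
\label{prop:density}
There is a time $t_1=o(\log n)$ with the following property. For every regular $y$ and every $B\subseteq E$ of diameter at most $m^2$ there is a probability density $g$ with respect to $\pi$ such that
\begin{align*}
\|P_vg-1\|_\infty&\leq n^{o(1)}e^{-cv}&&\text{for }0\leq v\leq T,\\
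\nu_t^y|_B&\approx\big((P_{t-t_1}g)\pi\big)\big|_B&&\text{for }t_1\leq t\leq T.
\end{align*}
Consequently, for $t_1\leq t\leq T$ we have $\nu_t^y|_B\approx(1+h_B)\pi|_B$, where $1+h_B$ is a probability density which depends only on the edges in $B$ and
\begin{equation}
\label{eq:h}
\|h_B\|_\infty\leq n^{o(1)}e^{-ct},\qquad\|h_B\|_2\leq n^{o(1)}e^{-\lambda_nt}.
\end{equation}
\end{proposition}

\section{Application}
\label{sec:application}

We now turn to the cutoff problem. Put
$$D_x(t):=\TV(\nu_t^x,\pi),\qquad D(t):=\max_xD_x(t),\qquad\tmix(\epsilon):=\inf\{t\geq0:D(t)\leq\epsilon\}.$$
The following theorem is our main result. Its proof is given in Appendix \ref{subsec:proofmain}.

\begin{theorem}
\label{thm:main}
Let $d\geq2$ and $q>1$, and suppose that (A1) and (A2) hold. Then the spectral gaps $\lambda_n$ converge to a limit $\lambda\in(0,1]$, and for every $\epsilon\in(0,1)$
\begin{equation}
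\label{eq:location}
\tmix(\epsilon)=\Big(\frac{d}{2\lambda}+o(1)\Big)\log n.
\end{equation}
Moreover, there are $c,C>0$, depending only on $d,p,q$, such that for every $\epsilon\in(0,1/2)$ and all sufficiently large $n$
\begin{equation}
\label{eq:window}
c\log\frac1\epsilon-C\leq\tmix(\epsilon)-\tmix(1-\epsilon)\leq C\log\frac1\epsilon.
\end{equation}
\end{theorem}

The lower bound in \eqref{eq:window} shows that the order of the window cannot be improved. Known results on the equilibrium measure make the theorem unconditional in the following cases.

\begin{corollary}
\label{cor:main}
The conclusions of Theorem \ref{thm:main} hold
\begin{enumerate}
\item for all $d\geq2$, all $q>1$ and all $p<p_c(q,d)$,
\item for $d=2$, all $q>1$ and all $p\neq p_c(q,2)$,
\item for $q=2$, all $d\geq2$ and all $p\neq p_c(2,d)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We check (A2). Let $B=B_r(e)$ and reveal under $\phi_B^1$ the open cluster of $\partial B$. If it contains no endpoint of $e$, then the unrevealed edges carry a free measure on a subset of $B$, and $e$ is open with conditional probability at most $\phi_B^0(e\text{ is open})$. Hence $\Delta(r)$ is at most the $\phi^1_B$-probability that an endpoint of $e$ is joined to $\partial B$. For $p<p_c$ this decays exponentially by Theorem \ref{thm:static}(2). For $d=2$, planar duality exchanges free and wired boundary conditions, and by Theorem \ref{thm:static}(3) it maps $p>p_c$ to a subcritical parameter. The remaining case is Theorem \ref{thm:static}(4).
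\end{proof}

\begin{remark}
For $d\geq3$, $q\neq2$ and $p>p_c$ we do not prove (A2), so there the theorem applies only to the extent that (A2) is known. We make no statement about $p=p_c$.
\end{remark}

\section{Appendix}
\label{sec:appendix}

\subsection{Proofs of Section \ref{sec:dependence}}
\label{subsec:proofs2}

\begin{proof}[Proof of Lemma \ref{lem:settled}]
We first show that
\begin{align}
\psi(2r)&\leq|B_k|\psi(r)^2+\Delta(k)&&\text{for }1\leq k\leq r,\label{eq:rec1}\\
\rho_n(2t)&\leq|B_k|\rho_n(t)^2+\Delta(k)&&\text{for }1\leq k\leq n/3,\ t\geq0.\label{eq:rec2}
\end{align}
For \eqref{eq:rec1} we work in $\IZ^d$. Consider three processes $Y^0\leq Y^*\leq Y^1$ in $B_{2r}(e)$ started at time zero: the free dynamics from the closed configuration, the free dynamics from its stationary law, and the wired dynamics from the open configuration. Let $\mathcal A$ be the event that $Y^0_r=Y^1_r$ on $B_k(e)$. Since $B_r(e')\subseteq B_{2r}(e)$ for $e'\in B_k(e)$, we have $\IP(\mathcal A^c)\leq|B_k|\psi(r)$. If $Y^0_{2r}(e)\neq Y^1_{2r}(e)$, then $e$ is not $r$-settled at time $2r$, and this event is independent of $\mathcal A$. This gives the first term.

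Next run the free and the wired dynamics $V^0\leq V^1$ in $B_k(e)$ during $[r,2r]$, both starting from $Y^*_r$. On $\mathcal A$ they enclose $Y^0$ and $Y^1$. By Theorem \ref{thm:static}(1) their initial law lies between $\phi^0_{B_k(e)}$ and $\phi^1_{B_k(e)}$. Monotonicity therefore yields $\IE V^1_{2r}(e)-\IE V^0_{2r}(e)\leq\Delta(k)$, which is the second term. The proof of \eqref{eq:rec2} is the same, with $X^0\leq Z\leq X^1$ in place of $Y^0\leq Y^*\leq Y^1$ and with the two extreme trajectories restarted at time $t$.

Put $k(a):=\lceil4a/c_1\rceil$ and $\zeta(a):=e^{-a}/(C_2a^d)$. Since $|B_{k(a)}|\leq Ca^d$ for $a\geq1$, we can choose first $C_2\geq1$ and then $a_0\geq1$ such that
\begin{equation}
\label{eq:doubling}
|B_{k(a)}|\zeta(a)^2+\Delta(k(a))\leq\zeta(2a)\qquad\text{for all }a\geq a_0.
\end{equation}
Comparison with the free and wired dynamics in a fixed box $B_k(e)$ shows that $\limsup_{r}\psi(r)\leq\Delta(k)$ for every $k$. So there is $r_0\geq k(a_0)$ with $\psi(r_0)\leq\zeta(a_0)$. As $k(2^ja_0)\leq2^jr_0$, induction with \eqref{eq:rec1} and \eqref{eq:doubling} gives $\psi(2^jr_0)\leq\zeta(2^ja_0)$ for all $j$. Since $\psi$ is non-increasing, $\psi(r)\leq Ce^{-cr}$.

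The test function $\omega\mapsto\omega(e)$ shows that $\lambda_n\leq1$. All trajectories agree at time $t$ if $X^0_t=X^1_t$. Applying this to the oscillation of an eigenfunction we obtain
\begin{equation}
\label{eq:gapcoupling}
e^{-\lambda_nt}\leq N\rho_n(t)\qquad\text{for all }t\geq0.
\end{equation}
The choice $t=\lfloor n/3\rfloor$ gives $\lambda_n\geq c$. Finally let $t\leq T$ and $a:=\lambda_nt+a_0$, and suppose that $\rho_n(t)\leq\zeta(a)$. Choose $j$ with $\log N<2^j\leq2\log N$. Then $k(2^ja)\leq n/3$, so \eqref{eq:rec2} and \eqref{eq:doubling} give
$$N\rho_n(2^jt)\leq Ne^{-2^ja}<e^{-\lambda_n2^jt}.$$
This contradicts \eqref{eq:gapcoupling}. Hence $\rho_n(t)>\zeta(a)$, which implies \eqref{eq:rholower}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:range}]
We use a coarse graining in the spirit of Pisztora \cite{Pi96}. For $i\in\{0,1\}$ we have $\phi^i_B(e\text{ is open})=\hat p+(p-\hat p)\phi^i_B(\cK^i_B(e))$. Together with Theorem \ref{thm:static}(1) this gives
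\begin{equation}
\label{eq:twoarm}
\pi(e\text{ is $r$-ambiguous})\leq\Delta(r)/(p-\hat p).
\end{equation}

Fix an integer $\kappa\geq4$ with $c_1\kappa>3d\log(1/\hat p)$. Let $L$ be a large integer, chosen below, and $r:=\kappa L$. For $z\in\IZ^d$ let $Q_z:=Lz+\{0,\dots,L-1\}^d$, and let $Q_z^+$ be the union of the cubes $Q_{z'}$ with $|z'-z|_\infty\leq1$. Let $F_z$ be the set of edges within distance $4r$ of $Q_z$. Call a vertex \emph{long} if an open path joins it to a vertex at distance $2r$ from it. We define an event $\mathcal G_z$ which depends only on $F_z$:
\begin{itemize}
\item If $p<p_c$, it says that $Q_z$ contains no long vertex.
\item If $p>p_c$, it says that $Q_z$ contains a long vertex, and that any two long vertices of $Q_z^+$ are joined by an open path in $F_z$.
\end{itemize}

We claim that $\pi(\mathcal G_z)\to1$ as $L\to\infty$, uniformly in $n\geq100r$. For $p<p_c$ this follows from Theorem \ref{thm:static}(1) and (2). Let $p>p_c$, and let $\phi$ be the infinite-volume wired measure. On the $r$-neighbourhood of $F_z$, both $\pi$ and $\phi$ lie between the free and the wired measure. Monotone couplings give $\TV(\pi|_{F_z},\phi|_{F_z})\leq2|F_z|\Delta(r)\to0$. Under $\phi$ the cube $Q_z$ meets an infinite cluster with probability tending to one. So the first part of $\mathcal G_z$ is likely.

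Suppose that two long vertices $v,v'\in Q_z^+$ are not joined in $F_z$. Fix a lattice path from $v$ to $v'$ in $Q_z^+$ with at most $3dL$ edges, and open its edges one after the other. Let $e'$ be the edge whose opening first joins $v$ and $v'$ in $F_z$. Just before this step $e'$ is closed, its endpoints are joined to $v$ and $v'$ respectively, and they are not joined to each other in $F_z\supseteq B_r(e')$. Since $v$ and $v'$ are long and $2r-3L\geq r+1$, the edge $e'$ is $r$-ambiguous at that moment. Every edge is open with conditional probability at least $\hat p$. Summing over $v$, $v'$ and $e'$ and using \eqref{eq:twoarm}, we see that the second part of $\mathcal G_z$ fails with probability at most
$$(3L)^{2d}\cdot3dL\cdot\hat p^{\,-3dL}\cdot\frac{C_1e^{-c_1\kappa L}}{p-\hat p}.$$
This tends to zero by the choice of $\kappa$, and the claim follows.

Put $t_0:=r$ and fix $t\geq t_0$. Call $z$ \emph{good} if all edges of $F_z$ are $r$-settled at time $t$ and $W_r^0(\cdot,t)\in\mathcal G_z$, and \emph{bad} otherwise. If $z$ is good, then $X_t^x\in\mathcal G_z$ for every $x$. The probability that $z$ is bad is at most $\pi(\mathcal G_z^c)+|F_z|\psi(r)$, which tends to zero as $L\to\infty$. Sites at mutual distances larger than $10\kappa+1$ are good or bad independently, and $\kappa$ does not depend on $L$. We can therefore fix $L$ such that any $j$ given sites are all bad with probability at most $(6d)^{-j}$.

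We may assume that $R\geq100r$ and that $e$ is incident to the origin. Let $\mathcal C$ consist of the cube $\{|z|_\infty\leq5\kappa\}$ and of all sites attached to it by nearest-neighbour paths of bad sites. Counting self-avoiding paths shows that $\mathcal C$ reaches $\{|z|_\infty\geq R/(4L)\}$ with probability at most $Ce^{-c_2R}$. Suppose that it does not, and let $\mathcal S$ be the exterior boundary of $\mathcal C$. All $z\in\mathcal S$ are good and satisfy $F_z\subseteq B_R(e)\setminus\{e\}$. By Lemma \ref{lem:boundary}, any two sites of $\mathcal S$ are linked within $\mathcal S$ by steps of sup-length one.

An open path from an endpoint of $e$ to $\partial B_R(e)$ visits some $Q_z$ with $z\in\mathcal S$, and it does so at a long vertex. For $p<p_c$ this is impossible. For $p>p_c$ all long vertices in these cubes are joined to each other in $\bigcup_{z\in\mathcal S}F_z$. In both cases $\cK^1_{B_R(e)}(e)$ implies $\cK^0_{B_R(e)}(e)$, so $e$ is not $R$-ambiguous.
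\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mdep}]
The expected number of updates in $[0,T]$ at which the updated edge is $R$-ambiguous equals $a_R(\mu)$. If there is none, then $X$ follows the truncated rule on $[0,T]$. Compare it with the process started from $X_s$ which uses only the noise on $B_{R^{d+3}}(e)$. Inside this box a disagreement can only be created by an update within distance $R$ of an earlier disagreement. A disagreement at $e$ therefore requires a time-ordered chain of $k:=R^{d+2}$ noise points in $[0,T]$ whose consecutive edges are within distance $R$. The expected number of such chains on the torus is at most
$$N\frac{(|B_R|T)^k}{k!}\leq N\Big(\frac{C}{R}\Big)^k\leq Ne^{-R},$$
because $T\leq R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:partition}]
Let $\mathcal U$ be the set of edges which are not $J$-settled at time $J$. Define a random map $\Psi$ by
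$$\Psi(x)(e):=\hat X_J^x(e)\ \text{ for }e\in\mathcal U,\qquad\Psi(x)(e):=W_J^0(e,J)\ \text{ for }e\notin\mathcal U.$$
Whenever $X_J^x=\hat X_J^x$ we have $\Psi(x)=X_J^x$. By tameness, we may thus replace $P_J$ by the kernel of $\Psi$ for both initial laws.

Split the set $\bigcup_{e\in\mathcal U}B_{2m}(e)$ into classes by linking edges at distance at most $2m$. Let $A$ be the union of the classes which meet $\Lambda$. For fixed noise, $\Psi(x)|_\Lambda$ depends only on $x|_A$. Hence every event $S$ which depends only on $\Lambda$ satisfies
$$\mu(\Psi^{-1}S)-a\mu'(\Psi^{-1}S)\leq\ex_a(\mu|_A,\mu'|_A).$$
We take the expectation over the noise. It remains to show that $A$ is sparse outside a negligible event.

A class of diameter larger than $m^2$ contains a sequence of edges of $\mathcal U$ with steps of length at most $6m$ whose ends are at least $m^2-4m$ apart. Select its first element. Then repeatedly select the successor of the last element lying within distance $m$ of the current selection. This produces $k=\lceil m/8\rceil$ edges of $\mathcal U$ with steps of length at most $7m$ and mutual distances larger than $m>2J$. Such edges are settled independently. By Lemma \ref{lem:settled} and \eqref{eq:scales} the probability of this is at most $N(|B_{7m}|\psi(J))^k\leq Ne^{-k}$, which is negligible.
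\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:density}]
Let $B^+$ be the $2m$-neighbourhood of $B$, so that $|B^+|\leq(\log n)^C$. Put
$$\ell:=\lceil(\log n)^{1/(4d)}\rceil,\qquad t_1:=J\ell,\qquad k:=J|B_{2\ell}|\leq C(\log n)^{3/4}.$$
Call $i\in\{1,\dots,J\}$ \emph{calm} if at most $k$ edges of $B^+$ fail to be $\ell$-settled at time $i\ell$. If $i$ is not calm, then $J$ of these edges have mutual distances larger than $2\ell$. This has probability at most $(|B^+|\psi(\ell))^J\leq e^{-c\ell J}$. Different indices $i$ use the noise in disjoint time intervals. So the probability that no index is calm is at most $e^{-c\ell J^2}\leq n^{-c\ell}$, which is negligible.

Let $\tau$ be the first calm index, and define for $\xi\in\{0,1\}^{B^+}$
$$f_i(\xi):=\frac{\IP(\tau=i,\ X^y_{i\ell}|_{B^+}=\xi)}{\pi|_{B^+}(\xi)}.$$
On the event in the numerator, $Z_{i\ell}|_{B^+}$ differs from $\xi$ in at most $k$ edges. Changing one edge changes $\pi|_{B^+}$ by a factor of at most $1/\min(\hat p,1-p)$. Therefore
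\begin{equation}
\label{eq:fi}
0\leq f_i\leq(C|B^+|)^k=n^{o(1)}.
\end{equation}

Let $\hat P_v(\xi,\cdot)$ be the law on $B$ of the localised dynamics after time $v$. It depends on the initial state only through its restriction $\xi$ to $B^+$. The noise after time $i\ell$ is independent of $\{\tau=i\}$ and $X^y_{i\ell}$. Since $y$ is regular, Proposition \ref{prop:mdep} gives the first relation in
$$\nu_t^y|_B\approx\sum_{i=1}^J\sum_\xi f_i(\xi)\,\pi|_{B^+}(\xi)\,\hat P_{t-i\ell}(\xi,\cdot)\approx\sum_{i=1}^J\big((f_i\pi)P_{t-i\ell}\big)\big|_B.$$
The second follows from the same proposition applied to $\pi$, together with \eqref{eq:fi}. By reversibility, the required approximation holds with
$$g:=\frac{1}{\IP(\tau\leq J)}\sum_{i=1}^JP_{t_1-i\ell}f_i.$$
As $f_i$ depends only on $B^+$, the oscillation of $P_vf_i$ is at most $\|f_i\|_\infty|B^+|\rho_n(v)$. With Lemma \ref{lem:settled} and \eqref{eq:fi} this proves the bound on $\|P_vg-1\|_\infty$. Finally, let $h_B$ be the conditional expectation under $\pi$ of $P_{t-t_1}g-1$ given the edges in $B$. Then \eqref{eq:h} follows from $\|P_vg-1\|_2\leq e^{-\lambda_nv}\|g-1\|_\infty$ and $t_1=o(\log n)$.
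\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{subsec:proofmain}

Fix $\gamma\in(0,1/(4d+12))$. From now on, error terms may also depend on $\gamma$. Put
$$t_*:=\frac{\log N}{2\lambda_n},\qquad u:=\Big(1-\frac{\gamma}{2d}\Big)t_*,\qquad M:=\lceil n^\gamma\rceil.$$
By Lemma \ref{lem:settled}, $t_*$ and $u$ are of order $\log n$. At the times $u-J$ and $u$, the bounds \eqref{eq:h} read
\begin{equation}
\label{eq:hu}
\|h_B\|_\infty\leq n^{-c},\qquad\|h_B\|_2^2\leq N^{-1}n^{\gamma/2+o(1)}.
\end{equation}
We prepare the proof with two results. The first shows that at time $u$ a fraction $2/M$ of the network is already close to equilibrium.

\begin{lemma}
\label{lem:slab}
Let $y$ be regular and $|\Lambda|\leq2N/M$. There is a probability density $G\leq2$ with respect to $\pi$, depending only on the edges in $\Lambda$, such that $\nu_u^y|_\Lambda\approx(G\pi)|_\Lambda$.
\end{lemma}

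\begin{proof}
It suffices to show that $\ex_2(\nu_u^y|_\Lambda,\pi|_\Lambda)$ is negligible, since the excess mass can then be moved to states where the density is below $2$. We apply Lemma \ref{lem:partition} to $\nu^y_{u-J}$ and $\pi$. Let $A$ be sparse with at most $|\Lambda|$ blocks $B$. By Corollary \ref{cor:grouping} and Proposition \ref{prop:density},
$$\nu^y_{u-J}|_A\approx\bigotimes_B(1+h_B)\pi|_B,\qquad\pi|_A\approx\bigotimes_B\pi|_B.$$
Under the last measure the $h_B$ are independent and centred, and $\sigma^2:=\sum_B\|h_B\|_2^2\leq n^{-\gamma/2+o(1)}$ by \eqref{eq:hu}. Let $\Pi:=\prod_B(1+h_B)\leq\exp(\sum_Bh_B)$. The value of $\ex_2$ for the two product measures is
$$\IE(\Pi-2)_+\leq(\IE\Pi^2)^{1/2}\,\IP(\Pi>2)^{1/2}\leq e^{\sigma^2/2}\,\IP\Big(\sum_Bh_B>\log2\Big)^{1/2}.$$
By \eqref{eq:hu} and Bernstein's inequality (Proposition \ref{prop:bernstein}) this is negligible.
\end{proof}

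The second result reassembles the network from $M$ independent slabs.

\begin{proposition}
\label{prop:product}
For every regular $y$ there are probability densities $g_1,\dots,g_M\leq2$ with respect to $\pi$ such that, uniformly in $J\leq v\leq T$,
$$D_y(u+v)=\TV\Big(\bigotimes_{i=1}^M(P_vg_i)\pi,\ \pi^{\otimes M}\Big)+o(1).$$
\end{proposition}

\begin{proof}
Write $\nu:=\nu_u^y$, $w:=\lceil n^{1/2}\rceil$ and $H:=\lceil n^{1/8}\rceil$.

\emph{Step 1: Choice of the slabs.} Divide the circle $\IR/n\IZ$ into $M$ equal arcs. For $1\leq j\leq H+1$ let $\Lambda_{i,j}$ be the set of edges whose midpoint has its first coordinate in the $i$-th arc, at distance at least $5jw$ from the ends of the arc. Let $G_i$ be the density which Lemma \ref{lem:slab} provides for $\Lambda_{i,1}$, and let $G_{i,j}$ be its conditional expectation under $\pi$ given the edges in $\Lambda_{i,j}$. The differences $G_{i,j}-G_{i,j+1}$ are orthogonal and $\|G_i-1\|_2\leq1$. So there is $j\leq H$, depending on $i$, with $\|G_{i,j}-G_{i,j+1}\|_2^2\leq1/H$. For this $j$ put
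$$\Lambda_i^+:=\Lambda_{i,j},\qquad\Lambda_i:=\Lambda_{i,j+1},\qquad g_i:=G_{i,j+1}.$$
Then $g_i$ depends only on $\Lambda_i$, but it describes $\nu$ on the larger slab:
\begin{equation}
\label{eq:collar}
\TV\big(\nu|_{\Lambda_i^+},(g_i\pi)|_{\Lambda_i^+}\big)\leq n^{-1/16}.
\end{equation}
The set $\Lambda_i^+$ contains the $5w$-neighbourhood of $\Lambda_i$, and different sets $\Lambda_i^+$ are at least $10w$ apart. At most $CNMHw/n\leq CNn^{\gamma-3/8}$ edges lie outside $\bigcup_i\Lambda_i$.

\emph{Step 2: A comparison law.} Change the law of the noise to $\IQ$, where
$$\frac{d\IQ}{d\IP}:=\prod_{i=1}^M\frac{g_i(W_w^0(\cdot,0))}{\IE g_i(W_w^0(\cdot,0))}.$$
The $i$-th factor depends only on the noise on the $w$-neighbourhood of $\Lambda_i$ before time zero, so the factors are independent. By \eqref{eq:finitary} each denominator is $1+O(N\psi(w))$, and each factor is at most $3$. Let $\mu$ be the law of $Z_0$ under $\IQ$. Then $(Z_t)_{t\geq0}$ is under $\IQ$ the dynamics started from $\mu$. Since $3^MMN\psi(w)$ is negligible, \eqref{eq:finitary} shows that
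\begin{equation}
\label{eq:mudensity}
\Big\|\frac{d\mu}{d\pi}-\prod_{i=1}^Mg_i\Big\|_{L^1(\pi)}\quad\text{is negligible.}
\end{equation}

An event determined by the noise on one box $B_w(e)$ is independent of all factors but at most one. Its $\IQ$-probability is therefore at most three times its $\IP$-probability. We apply this to the event that some edge of $B_T(e)$ is not $m$-settled at time $t$ or that $e$ is $T$-ambiguous in $W_m^0(\cdot,t)$. By Lemmas \ref{lem:settled} and \ref{lem:range} this event is negligible. It follows that $a_T(\mu)$ is negligible, so $\mu$ is tame. It also follows that $\IQ(Z_0\neq W_m^0(\cdot,0))$ is negligible.

\emph{Step 3: Comparison of $\nu$ and $\mu$.} Let $A$ be sparse. For $1\leq i\leq M$ let $A_i\subseteq\Lambda_i^+$ be the union of the blocks within distance $3w$ of $\Lambda_i$, and let $A_0$ be the union of the remaining blocks. Consider the $m$-neighbourhood of $A_0$ and, for each $i\geq1$, the union of the $m$-neighbourhood of $A_i$ with the $w$-neighbourhood of $\Lambda_i$. These $M+1$ sets are disjoint. Hence the restrictions of $W_m^0(\cdot,0)$ to $A_0,\dots,A_M$ are independent under $\IQ$. By Step 2 and Corollary \ref{cor:grouping},
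$$\mu|_A\approx\pi|_{A_0}\otimes\bigotimes_{i=1}^M(g_i\pi)|_{A_i},\qquad\nu|_A\approx\nu|_{A_0}\otimes\bigotimes_{i=1}^M\nu|_{A_i}.$$
By \eqref{eq:collar}, the factors with $i\geq1$ contribute at most $Mn^{-1/16}=o(1)$ to the distance between these measures, because $\gamma<1/20$. The set $A_0$ has at most $CNn^{\gamma-3/8}$ blocks. By \eqref{eq:hu} they satisfy
$$\sum_{B\subseteq A_0}\|h_B\|_2^2\leq n^{3\gamma/2-3/8+o(1)}=o(1).$$
Corollary \ref{cor:grouping}, Proposition \ref{prop:density} and Lemma \ref{lem:products} now give $\TV(\nu|_{A_0},\pi|_{A_0})=o(1)$. Thus $\TV(\nu|_A,\mu|_A)=o(1)$ uniformly in $A$. Lemma \ref{lem:partition} with $\Lambda=E$ yields
\begin{equation}
\label{eq:numu}
\TV(\nu P_v,\mu P_v)\leq\TV(\nu P_J,\mu P_J)=o(1)\qquad\text{for all }v\geq J.
\end{equation}

\emph{Step 4: Evolution of the product.} By \eqref{eq:mudensity}, \eqref{eq:numu} and reversibility,
$$D_y(u+v)=\frac12\Big\|P_v\Big(\prod_ig_i\Big)-1\Big\|_{L^1(\pi)}+o(1).$$
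We now use the localised dynamics at the larger scale $R:=\lfloor n^{1/(4d+12)}\rfloor$, for which $2R^{d+3}\leq w$. Write $\hat P_vF(x):=\IE F(\hat X_v^x)$. By Lemma \ref{lem:range} and Proposition \ref{prop:mdep}, every $F\geq0$ satisfies
\begin{equation}
\label{eq:bigscale}
\|P_vF-\hat P_vF\|_{L^1(\pi)}\leq CNTe^{-cR}\|F\|_\infty.
\end{equation}
By the choice of $\gamma$ we have $M=o(R)$, so this error stays negligible when multiplied by $M2^M$. Different slabs use disjoint parts of the noise, and hence
$$\hat P_v\Big(\prod_ig_i\Big)=\prod_i\hat P_vg_i.$$
The function $\hat P_vg_i$ takes values in $[0,2]$ and depends only on the $w$-neighbourhood of $\Lambda_i$. By \eqref{eq:finitary} with $r=w$, the joint law of these functions under $\pi$ is within $(M+1)N\psi(w)$ of the product of their laws. This error is still negligible after multiplication by $2^M$. So we may evaluate the factors at independent samples from $\pi$. Replacing each $\hat P_vg_i$ by $P_vg_i$ with the help of \eqref{eq:bigscale} completes the proof.
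\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Convergence of the gaps.} Let $\chi(\omega):=\omega(e)-\pi(e\text{ is open})$ and $\Gamma_n(t):=\operatorname{Cov}(Z_0(e),Z_t(e))$. Then $\Gamma_n(2v)=\|P_v\chi\|_2^2\leq e^{-2\lambda_nv}$. We take $v=\log n$ and prove a matching lower bound. Condition on the state at time $t_0$, which is regular outside a negligible event, and apply Proposition \ref{prop:density} with $B=\{e\}$. Since $|\pi(g\,P_v\chi)|\leq n^{o(1)}\|P_v\chi\|_2$, we find up to a negligible error that
$$\rho_n(t_0+t_1+v)\leq2\max_{y\text{ regular}}|\nu^y_{t_1+v}(\chi)|\leq n^{o(1)}\|P_v\chi\|_2.$$
By \eqref{eq:rholower} the left hand side is at least $n^{-o(1)}e^{-\lambda_nv}$. Therefore
\begin{equation}
\label{eq:gapcov}
\Gamma_n(2\log n)=n^{-2\lambda_n+o(1)}.
\end{equation}
For $r\leq n/3$, $\Gamma_n(t)$ is within $C\psi(r)$ of $\operatorname{Cov}(W_r^0(e,0),W_r^0(e,t))$, which does not depend on $n$. So there is a function $\Gamma$ with $\sup_t|\Gamma_n(t)-\Gamma(t)|\leq Ce^{-cn}$, and \eqref{eq:gapcov} also holds with $\Gamma$ in place of $\Gamma_n$. By the spectral theorem each $\Gamma_n$ is non-increasing and log-convex, and so is $\Gamma$. Hence $\lambda:=-\lim_{t\to\infty}t^{-1}\log\Gamma(t)$ exists and $\lambda_n\to\lambda$. Lemma \ref{lem:settled} shows that $\lambda\in(0,1]$.

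\emph{Lower bound in \eqref{eq:location}.} Let $\eta\in(0,1)$ and $t:=(1-\eta)t_*$. By \eqref{eq:rholower}, the expected numbers of open edges in $X^1_{t_0+t}$ and $X^0_{t_0+t}$ differ by
$$N\rho_n(t_0+t)\geq N^{(1+\eta)/2-o(1)}.$$
Conditioning on the state at time $t_0$, we find a regular $y$ for which the expected numbers of open edges under $\nu_t^y$ and $\pi$ differ by at least a third of this. Both variances are at most $N^{1+o(1)}$ by Corollary \ref{cor:grouping}. Chebyshev's inequality gives $D(t)\to1$.

\emph{Upper bound in \eqref{eq:location}.} For regular $y$ take the densities of Proposition \ref{prop:product} and put
$$S_y(t):=\sum_{i=1}^M\|P_{t-u}g_i-1\|_2^2,\qquad t\geq u.$$
This function is log-convex, $S_y(u)\leq M$, and
\begin{equation}
\label{eq:Sdecay}
S_y(t+v)\leq e^{-2\lambda_nv}S_y(t)\qquad\text{for }v\geq0.
\end{equation}
Proposition \ref{prop:product} and Lemma \ref{lem:products} show that for $u+J\leq t\leq u+T$
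\begin{equation}
\label{eq:sandwich}
1-e^{-S_y(t)/12}-o(1)\leq D_y(t)\leq\tfrac12\big(e^{S_y(t)}-1\big)^{1/2}+o(1).
\end{equation}
By the Markov property and Corollary \ref{cor:grouping},
\begin{equation}
\label{eq:burnin}
D(t_0+t)\leq\max_{y\text{ regular}}D_y(t)+o(1).
\end{equation}
At $t=t_*+\gamma\lambda_n^{-1}\log n$ we have $S_y(t)\leq Mn^{-2\gamma}\to0$, and hence $D(t_0+t)\to0$. Since $\gamma$ can be taken arbitrarily small, \eqref{eq:location} follows.

\emph{Upper bound in \eqref{eq:window}.} We now keep $\gamma$ fixed. By \eqref{eq:location}, all times used below lie in the range of \eqref{eq:sandwich} when $n$ is large. Let $t:=\tmix(1-\epsilon)$. Every regular $y$ satisfies $D_y(t)\leq1-\epsilon$, so $S_y(t)\leq12\log(2/\epsilon)$ by \eqref{eq:sandwich}. Put
$$v:=\frac{1}{2\lambda_n}\log\frac{12\log(2/\epsilon)}{\epsilon^2}.$$
Then $S_y(t+v)\leq\epsilon^2$ by \eqref{eq:Sdecay}. Now \eqref{eq:sandwich} and \eqref{eq:burnin} give $D(t_0+t+v)\leq\epsilon/\sqrt2+o(1)\leq\epsilon$. The window is thus at most $t_0+v\leq C\log(1/\epsilon)$.

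\emph{Lower bound in \eqref{eq:window}.} Let $t:=\tmix(1/2)-t_0-1$. By \eqref{eq:burnin} and \eqref{eq:sandwich} there is a regular $y$ with $S_y(t)\geq1/2$. By \eqref{eq:location} we have $t-u=(\gamma+o(1))\log n/(4\lambda)$. Log-convexity and $S_y(u)\leq M$ give, for every $v\geq0$,
$$S_y(t+v)\geq\frac12\exp\Big(-v\,\frac{\log(2M)}{t-u}\Big)\geq\frac12e^{-5\lambda v}.$$
For fixed $v$ and large $n$, \eqref{eq:sandwich} then yields $D(t+v)\geq e^{-5\lambda v}/48$. If $\epsilon\leq1/96$, we choose $v$ with $e^{-5\lambda v}=96\epsilon$ and obtain
$$\tmix(\epsilon)-\tmix(1-\epsilon)\geq\tmix(\epsilon)-\tmix(1/2)\geq\frac{1}{5\lambda}\log\frac{1}{96\epsilon}-t_0-1.$$
For larger $\epsilon$ the bound is trivial once $C$ is large enough.
\end{proof}

\subsection{Useful Results}

We list here the facts from the literature which were used above. The first concerns the equilibrium measure.

\begin{theorem}
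\label{thm:static}
Let $d\geq2$ and $q\geq1$.
\begin{enumerate}
\item (Grimmett \cite{Gr06}, Chapters 3--5.) The marginal on a finite edge set $B$ of $\pi$, of a free or wired measure on a larger set, or of the infinite-volume wired measure $\phi$ stochastically dominates $\phi^0_B$ and is dominated by $\phi_B^1$. The measure $\phi$ is translation invariant, and for $p>p_c$ it almost surely has an infinite cluster.
\item (Duminil-Copin, Raoufi and Tassion \cite{DRT19}.) Let $p<p_c$. Under the wired measure on $[-r,r]^d$, the origin is joined to the boundary with probability at most $e^{-cr}$.
\item (Beffara and Duminil-Copin \cite{BD12}.) For $d=2$, $p_c$ equals the self-dual point $\sqrt q/(1+\sqrt q)$.
\item (Duminil-Copin, Goswami and Raoufi \cite{DGR20}.) For $q=2$, $d\geq3$ and $p>p_c$, $\Delta(r)$ decays exponentially in $r$.
\end{enumerate}
\end{theorem}

A proof of the next lemma can be found in Tim\'ar \cite{Ti13}.

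\begin{lemma}
\label{lem:boundary}
Let $d\geq2$ and let $\mathcal C\subseteq\IZ^d$ be finite and connected. Its exterior boundary is the set of sites outside $\mathcal C$ which have a neighbour in $\mathcal C$ and are connected to infinity in $\IZ^d\setminus\mathcal C$. This set is connected under steps of sup-length one.
\end{lemma}

We use Bernstein's inequality in the following form (see e.g. \cite{BLM13}).

\begin{proposition}
\label{prop:bernstein}
Let $Y_1,\dots,Y_k$ be independent and centred with $|Y_i|\leq a$ and $\sum_i\IE Y_i^2\leq\sigma^2$. Then $\IP(\sum_iY_i\geq x)\leq\exp\big(-x^2/(2(\sigma^2+ax))\big)$ for all $x>0$.
\end{proposition}

The last lemma contains two standard bounds for product measures.

\begin{lemma}
\label{lem:products}
Let $f_i$ be probability densities with respect to probability measures $\pi_i$, and let $S:=\sum_i\|f_i-1\|^2_{L^2(\pi_i)}$. Then
$$\TV\Big(\bigotimes_if_i\pi_i,\bigotimes_i\pi_i\Big)\leq\tfrac12(e^S-1)^{1/2}.$$
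If $f_i\leq2$ for all $i$, the distance is at least $1-e^{-S/12}$.
\end{lemma}

\begin{proof}
The product density has variance $\prod_i(1+\|f_i-1\|_{L^2(\pi_i)}^2)-1\leq e^S-1$, which gives the upper bound. One minus the distance is at most $\prod_i\pi_i(\sqrt{f_i})$. If $f_i\leq2$, then
$$1-\pi_i\big(\sqrt{f_i}\big)=\frac12\,\pi_i\left(\frac{(f_i-1)^2}{(1+\sqrt{f_i})^2}\right)\geq\frac1{12}\|f_i-1\|_{L^2(\pi_i)}^2,$$
which gives the lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD12} V. Beffara and H. Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\geq1$. \emph{Probability Theory and Related Fields}, 153:511--542, 2012.

\bibitem{BG23} A. Blanca and R. Gheissari. On the tractability of sampling from the Potts model at low temperatures via random-cluster dynamics. arXiv:2304.03182, 2023.

\bibitem{BS17} A. Blanca and A. Sinclair. Random-cluster dynamics in $\IZ^2$. \emph{Probability Theory and Related Fields}, 168:821--847, 2017.

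\bibitem{BLM13} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{DGR20} H. Duminil-Copin, S. Goswami, and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Communications in Mathematical Physics}, 374:891--921, 2020.

\bibitem{DRT19} H. Duminil-Copin, A. Raoufi, and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Annals of Mathematics}, 189:75--99, 2019.

\bibitem{GS20} S. Ganguly and I. Seo. Information percolation and cutoff for the random-cluster model. \emph{Random Structures \& Algorithms}, 57:770--822, 2020.

\bibitem{GhS22} R. Gheissari and A. Sinclair. Spatial mixing and the random-cluster dynamics on lattices. arXiv:2207.11195, 2022.

\bibitem{Gr06} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

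\bibitem{HS22} M. Harel and Y. Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. \emph{Electronic Journal of Probability}, 27, 2022.

\bibitem{Kr19} A. Krei{\ss}. Correlation bounds, mixing and $m$-dependence under random time-varying network distances with an application to Cox-processes. arXiv:1906.03179, 2019.

\bibitem{LP17} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. American Mathematical Society, second edition, 2017.

\bibitem{LS13} E. Lubetzky and A. Sly. Cutoff for the Ising model on the lattice. \emph{Inventiones Mathematicae}, 191:719--755, 2013.

\bibitem{LS14} E. Lubetzky and A. Sly. Cutoff for general spin systems with arbitrary boundary conditions. \emph{Communications on Pure and Applied Mathematics}, 67:982--1027, 2014.

\bibitem{LS16} E. Lubetzky and A. Sly. Information percolation and cutoff for the stochastic Ising model. \emph{Journal of the American Mathematical Society}, 29:729--774, 2016.

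\bibitem{MO94} F. Martinelli and E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Communications in Mathematical Physics}, 161:447--486, 1994.

\bibitem{NS19} D. Nam and A. Sly. Cutoff for the Swendsen--Wang dynamics on the lattice. \emph{Annals of Probability}, 47, 2019. arXiv:1805.04227.

\bibitem{PS25} F. Pedrotti and J. Salez. A new cutoff criterion for non-negatively curved chains. arXiv:2501.13079, 2025.

\bibitem{Pi96} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probability Theory and Related Fields}, 104:427--466, 1996.

\bibitem{Ti13} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proceedings of the American Mathematical Society}, 141:475--480, 2013.

\bibitem{YS26} S. Yang and A. Sly. Information percolation and cutoff for Potts Glauber dynamics. arXiv:2608.26259, 2026.

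\end{thebibliography}

\end{document}
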